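\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
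\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}

\begin{document}

\title[Non-selfdual cuspidal cohomology in every rank]
{Non-selfdual cuspidal cohomology for $\GL(n)/\Q$ in every rank $n\ge 3$,
with an automorphy criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Ash asked whether congruence subgroups of $\SL(n,\Z)$ have cuspidal
cohomology classes that are neither selfdual nor monomial (see \cite{RW}).
For $n=3$ such classes have been found by computer (\cite{AGG}, \cite{vGT},
\cite{Po}). Ramakrishnan and Wang \cite{RW} obtained them for $n=6$ from the
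functorial product on $\GL(2)\times\GL(3)$, and for $n=4$ by induction from an
imaginary quadratic field. Their classes come from smaller groups, and neither
construction gives anything when $n$ is prime. The classes computed for $n=4$
in \cite{AGM} are also lifts, and those of \cite{BCG} are selfdual. So behind
Ash's question lies a sharper one: does $\GL(n)/\Q$ have cohomological cusp
forms that come from no smaller group at all? We know of no example in the
literature with $n\ge4$, and of only finitely many, up to twist, with $n=3$.

We answer this question for all $n$. \emph{For every $n\ge3$ there are
infinitely many twist classes of cusp forms on $\GL(n)/\Q$ that contribute to
cohomology with constant coefficients and whose Galois representations have
Zariski dense image in $\GL(n)$.} They are attached to fibres of one explicit
local system (Theorem~\ref{TM:B}). For large $X$, at least a constant times
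$X^{1/n}$ of these classes have level at most $X$, and all of them are
primitive in the sense of \cite{RW} (Theorem~\ref{TM:C}). The levels are
large, and we say nothing about non-constant coefficients.

The local system is obtained from the rigid even and odd families of Simpson
\cite{Si} by a quadratic pullback, a cubic twist and a middle convolution
\cite{Ka2}. The twist is ramified at two conjugate points. This destroys
selfduality but keeps the system defined over $\Q$, a device used in rank $3$
by van Geemen and Top \cite{vGT}; see also \cite{Det}. There is a rational
cusp whose monodromy is a single Jordan block. As in \cite{HST}, this controls
the fibres near the cusp.

Potential automorphy would not give cohomology over $\Q$. Instead we deform
the parameters of the local system by roots of unity, as Darmon \cite{Da} did
in rank two (see also \cite{GPR}). Five congruences lead to a symmetric power
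of a classical newform. The lifting theorems of \cite{ACC}, \cite{MT} and
\cite{ANT} apply to none of them: the field always contains $\zeta_p$, two of
the primes are $2$ and $3$, and the last residual representation is trivial.

We therefore prove an automorphy criterion (Theorem~\ref{TM:A}) that covers
all five. The idea is to join two congruent Galois representations by a
one-parameter family, after a solvable base change and at the cost of
ramification at Taylor--Wiles primes. The family is built by a Newton
iteration in the spirit of the relative deformation theory of \cite{FKP}. We
then patch as in \cite{CG}, choosing the Taylor--Wiles primes in
characteristic zero as in \cite{Pan}, \cite{NT2} and \cite{AHTW}. The closest
earlier result is a theorem of Thorne \cite{Th} for $\GL(2)$, in which the two
representations are congruent modulo a high power of $p$; see also \cite{DT}.
In the residually trivial case the patched module need not be finitely
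generated. We treat it by local duality, an argument suggested to us by
Brochard's freeness criterion \cite{Br}.

\section{The Automorphy Criterion}

Let $n\ge2$. ``Cusp form'' stands for cuspidal automorphic representation. A
cusp form has \emph{weight zero} if its infinitesimal character is that of the
trivial representation. We write $\epsilon$ for the $p$-adic cyclotomic
character and $\bar\rho$ for the semisimplified reduction of $\rho$. For each
$p$ we fix $\iota:\overline\Q_p\simeq\C$.

Let $F$ be totally real or CM, and let $\pi$ be a cusp form of weight zero on
$\GL(n)/F$. It has a Galois representation $r_\iota(\pi)$ (\cite{HLTT},
\cite{Sc}), and by \cite{Va}
\begin{equation}\label{EQ:201}
{\rm WD}(r_\iota(\pi)|_{G_{F_v}})^{\rm ss}\simeq
\iota^{-1}{\rm rec}(\pi_v\otimes|\det|^{(1-n)/2})^{\rm ss}\qquad(v\nmid p).
\end{equation}

Call a $p$-adic representation of a local Galois group \emph{special} if it
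has the following two properties. On an open subgroup it is upper triangular
with diagonal $1,\epsilon^{-1},\dots,\epsilon^{1-n}$, and the monodromy
operator of its Weil--Deligne representation has rank $n-1$. (In residue
characteristic $p$ the first property implies potential semistability
\cite{PR}.)

Let $\Sigma$ be a finite set of at least two primes, with $p\in\Sigma$. A
continuous representation $\rho:G_F\to\GL_n(\overline\Q_p)$ is \emph{of type
$\Sigma$} if it is irreducible, unramified almost everywhere, special above
$\Sigma$, and potentially unramified elsewhere. A cusp form is \emph{of type
$\Sigma$} if it has weight zero, is a twist of the Steinberg representation
above $\Sigma$, and has zero monodromy operator elsewhere. We call $\rho$
\emph{$\Sigma$-automorphic} if $\rho\simeq r_\iota(\pi)$ with $\pi$ of type
$\Sigma$.

A representation of type $\Sigma$ is irreducible on every open subgroup
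(Lemma~\ref{T:302}). So its $\Sigma$-automorphy is preserved by base change
and descent in solvable Galois extensions of totally real or CM fields
\cite[Proposition 6.5.13]{ACC}.

Finally let $F$ be an imaginary CM field, with maximal real subfield $F^+$ and
a complex conjugation $c\in G_{F^+}$. We call $\rho$ \emph{polarized} if there
is a nondegenerate symmetric form with
$\langle\rho(g)x,\rho(cgc)y\rangle=\epsilon^{1-n}(g)\langle x,y\rangle$.
Equivalently, $\rho$ extends to a homomorphism from $G_{F^+}$ to the group
$\G_n=(\GL_n\times\GL_1)\rtimes\Z/2$ with multiplier
$\epsilon^{1-n}\delta_{F/F^+}^n$ \cite[\S2.1]{CHT}.

\begin{main}\label{TM:A}
Let $F$ be an imaginary CM field, and let
$\rho_0,\rho_1:G_F\to\GL_n(\overline\Q_p)$ be of type $\Sigma$. Assume one of
the following.

\textnormal{(i)} $\bar\rho_0\simeq\bar\rho_1$ is irreducible, and there is
$\sigma\in G_\Q$, fixing the Galois closure of $F(\zeta_{p^\infty})$, such that
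$\bar\rho_0(g\sigma g^{-1})$ has $n$ distinct eigenvalues for all $g\in G_\Q$.

\textnormal{(ii)} $p$ is odd, $\zeta_p\in F$, both $\rho_i$ are polarized, and
both $\bar\rho_i$ are trivial.

If $\rho_0$ is $\Sigma$-automorphic, then so is $\rho_1$.
\end{main}

\emph{Remark.} Case (i) allows every $p$, including $2$ and the divisors of
$n$. It allows $\zeta_p\in F$, and it has no adequacy hypothesis.

The proof occupies sections 6 to 8. The application comes first.

\section{Preliminaries on local systems}

We consider local systems on $X=\mathbb P^1-(Z\cup\{\infty\})$, with $Z$
finite, over a field $k$. The local monodromies are written $g_a$. To
\emph{twist by $\beta$ at $a$} is to tensor with the rank one system having
monodromy $\beta$ at $a$ and $\beta^{-1}$ at $\infty$. Call a nontrivial local
system of rank $r$ \emph{tight} if it is absolutely irreducible, $g_\infty$ is
regular unipotent, and
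\begin{equation}\label{EQ:301}
\sum_{a\in Z}\rk(g_a-1)\le r+1.
\end{equation}

Let $\MC_\lambda$ be middle convolution (\cite{Ka2}, and \cite{DR} for
arbitrary $k$). It commutes with affine changes of coordinate. On irreducible
systems of rank at least two its inverse is $\MC_{1/\lambda}$, and
$(\MC_\lambda\cF)^\vee\simeq\MC_{1/\lambda}(\cF^\vee)$.

\begin{lemma}\label{T:301}
Let $\cF$ be tight of rank $r$, and let $\lambda\ne0,1$. Then equality holds
in \eqref{EQ:301}, and $\MC_\lambda\cF$ is absolutely irreducible of rank
$r+1$. If $G_a$ denotes its local monodromy, then $\lambda G_\infty$ is regular
unipotent, and for $a\in Z$
\[
G_a|_{\im(G_a-1)}\simeq\lambda g_a|_{\im(g_a-1)}.
\]
If $\cF$ and $\lambda$ are defined over a discrete valuation ring, and the
hypotheses hold over both its fraction field and its residue field, then
$\MC_\lambda$ commutes with reduction.
\end{lemma}

\begin{proof}
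The convolution is realized on $\bigoplus_a\im(g_a-1)$ modulo a copy of
$\ker(g_\infty-\lambda)$, which here is zero. The $G_a$ are given by
polynomials in $\lambda$ and the $g_a$. Irreducibility and the Jordan forms
are in \cite{DR}. In particular $G_\infty$ has a block of size $r+1$ with
eigenvalue $\lambda^{-1}$, which forces equality in \eqref{EQ:301}. Over a
valuation ring, therefore, no $\rk(g_a-1)$ drops on reduction. So each
$\im(g_a-1)$ is a direct summand, and the construction commutes with reduction.
\end{proof}

We often combine this with Sylvester's inequality for an operator $G$ on a
space of dimension $d$:
\begin{equation}\label{EQ:302}
\rk(G-\beta)\le d-\rk(G-\alpha)+\rk\big((G-\alpha)(G-\beta)\big).
\end{equation}

As an example, start with the rank one system having monodromy $\lambda\neq1$
at $0$ and $\lambda^{-1}$ at $1$. Apply $\MC_{1/\lambda}$ and twist by
$\lambda$ at $0$, and do this $n-1$ times. We get the hypergeometric system
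$\cH(\lambda)$ of rank $n$. Here $g_\infty$ and $\lambda^{-1}g_0$ are regular
unipotent, and $g_1$ is a pseudo-reflection of determinant $\lambda^{-n}$. By
Levelt's theorem \cite[\S3]{BH}, $g_\infty^{-1}$ and $g_0$ are the companion
matrices of $(T-1)^n$ and $(T-\lambda)^n$ in a suitable basis. The same theorem
shows that $\cH(\lambda)$ is the only irreducible system with such local
monodromy. There is none for $\lambda=1$.

\begin{lemma}\label{T:302}
Let $\Gamma\subset\GL_n(k)$ be absolutely irreducible, with Zariski closure
$G$.

\textnormal{(a)} A normal subgroup of $\Gamma$ containing a multiple of a
regular unipotent element is absolutely irreducible.

\textnormal{(b)} Suppose that $k$ has characteristic zero and $\Gamma$ contains
a regular unipotent element. Then the derived group of $G^0$ contains a
principal $\SL_2$. It is either $\SL_n$ or selfdual in the given
representation.

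\textnormal{(c)} If $\Gamma$ contains a pseudo-reflection whose determinant has
infinite order, then $G^0$ contains an element with $n$ distinct eigenvalues.
\end{lemma}

\begin{proof}
In (a) the subgroup acts semisimply and indecomposably. Part (b) follows from
the Jacobson--Morozov theorem and the classification in \cite[11.6]{Ka1}. In
(c), the reductive group $G^0$ has a cocharacter $\nu$ with weights
$(1,0,\dots,0)$. Let $T$ be a maximal torus containing it. The sum of the
$N_G(T)$-conjugates of $\nu$ is central in $G$, so it is a nontrivial scalar
cocharacter. Every weight space of $T$ thus lies in the weight one line of a
conjugate of $\nu$.
\end{proof}

Now let $\W$ be an irreducible complex local system of rank $n$ on $X$, with
$g_\infty$ a multiple of a regular unipotent element. Suppose that it is built
from a rank one system by twists, pullbacks and convolutions as in
Lemma~\ref{T:301}. Suppose also that all parameters are roots of unity in a
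cyclotomic field $F_1$, over which all points and maps are defined. Let $w$ be
the coordinate on $X$. The tangential base point given by $1/w$ at $\infty$
splits $\pi_1(X_{F_1})\to G_{F_1}$.

\begin{lemma}\label{T:303}
For each $p$, the system $\iota^{-1}\W$ extends uniquely to a representation
$\rho_{\W,p}$ of $\pi_1(X_{F_1})$ in which $G_{F_1}$ acts trivially on the
eigenline of $g_\infty$. Moreover:

\textnormal{(a)} $G_{F_1}$ acts triangularly with diagonal
$1,\dots,\epsilon^{1-n}$, and $\epsilon^{n(n-1)/2}\det\rho_{\W,p}$ has finite
order.

\textnormal{(b)} For two primes $p$, the representations extend over
$\OO_{F_1}[1/D]$ for some $D$, and have the same Frobenius polynomials there.

\textnormal{(c)} If $X$ is defined over $\Q$ and $G_\Q$ fixes the class of
$\W$, then $\rho_{\W,p}$ extends to $\pi_1(X_\Q)$.
\end{lemma}

\begin{proof}
Carry out the construction with $p$-adic Kummer sheaves over $F_1$. At each
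stage the sheaves are pure, and they are compatible as $p$ varies. Indeed a
stalk of a convolution is the top weight quotient of a group $H^1_c$, whose
Frobenius polynomial is given by the trace formula. The group $G_{F_1}$
preserves the eigenline, and we twist by the inverse of its character there.

Conjugation by $G_{F_1}$ multiplies the logarithm of the unipotent part of
$g_\infty$ by $\epsilon$, and the geometric determinant has finite order. This
gives (a). Compatible sheaves on a curve over a finite field have compatible
semisimplified local representations at the missing points
\cite[Th\'eor\`eme 9.8]{De}. So the characters by which we twisted are
compatible, which gives (b). For (c), let $g\in G_\Q$ act by the unique
intertwining operator that fixes the eigenline pointwise.
\end{proof}

\begin{lemma}\label{T:304}
Let $K$ be a nonarchimedean local field containing $F_1$. The following holds
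for all $b\in K^\times$ with valuation outside a finite set. Suppose that
$w_j\in X(K)$ tends to $\infty$, and that $bw_j\to1$ in the profinite
completion of $K^\times$. Then the fibre $\rho_j$ of $\rho_{\W,p}$ at $w_j$ is
special for large $j$.
\end{lemma}

\begin{proof}
Let $\rho^{(b)}$ be the representation of $G_K$ at the tangential base point
rescaled by $b$. It is $\rho^{(1)}$ multiplied by $g_\infty$ raised to the
Kummer cocycle of $b$. On an open subgroup it has diagonal
$1,\dots,\epsilon^{1-n}$. Its $n-1$ successive extension classes differ from
those of $\rho^{(1)}$ by the Kummer class of $b$. Once finitely many valuations
of $b$ are excluded, all these classes have nonzero valuation, so $\rho^{(b)}$
is special.

On a small punctured disc around $\infty$, a finite \'etale cover of $X_K$ is
the restriction of a cover of $\mathbb G_m$. Hence, after conjugation,
$\rho_j\to\rho^{(b)}$ uniformly, with coefficients in a fixed $p$-adic field
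$E$. If the residue characteristic is not $p$, it follows at once that the
monodromy operator of $\rho_j$ has rank $n-1$ for large $j$.

Let the residue characteristic be $p$. A geometrically irreducible local
system is de Rham after a twist by a character $\chi$ of $G_K$ \cite{Pe}. So
the $\rho_j\otimes\chi$ are de Rham with fixed Hodge--Tate weights. Their
inertial types have traces in $E$, hence bounded order. As $K$ has finitely
many extensions of bounded degree, they all become semistable over one finite
extension.

The semistable lifts of given Hodge type form a closed subscheme of the framed
deformation space, and their $(\varphi,N)$-modules form a family on its
generic fibre \cite[2.5.5, 2.6.2]{Ki}. Thus $\rho^{(b)}\otimes\chi$ lies on
this subscheme, and $\chi$ is de Rham. So $\rho_j$ has Hodge--Tate weights
$0,\dots,n-1$ at every embedding, and $N^{n-1}\ne0$ for large $j$. Its Newton
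and Hodge polygons then coincide, so the $\ker N^i$ are weakly admissible.

In either case $\rho_j$ is triangular with diagonal
$\psi,\dots,\psi\epsilon^{1-n}$, and $\psi$ has finite order by
Lemma~\ref{T:303}(a).
\end{proof}

\section{Non-selfdual cusp forms on $\GL(n)/\Q$}

Fix $n\ge3$ and write $n=2m+e$ with $e\in\{0,1\}$. Let $k$ have characteristic
different from $2$, and let $x,\lambda\in k^\times$ with $x\ne-1$ and
$\lambda\ne1$. We build a local system $\V(x,\lambda)$ of rank $n$ in three
steps.

\emph{Step 1.} Put $\beta_j=-1/x$ for odd $j$ and $\beta_j=x$ for even $j$, so
that $\beta_j\beta_{j+1}=-1$. We define tight systems $\cS_j$ of rank $j$ with
two finite singular points, whose monodromies $g,h$ satisfy
\begin{gather*}
(g-1)(g-\beta_j)=0,\qquad \rk(g-1)=\lceil j/2\rceil,\\
\rk\big((h-1)(h-\beta_{j+1})\big)\le1,\qquad \rk(h-1)=\lfloor j/2\rfloor+1.
\end{gather*}
For $j=1$ take $g=-1/x$ and $h=-x$. Let $\cS_{j+1}$ be $\MC_{-1}\cS_j$, twisted
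by $\beta_{j+1}$ at the first point and by $\beta_j$ at the second.
Lemma~\ref{T:301} gives the quadratic conditions for $j+1$, and \eqref{EQ:302}
gives the two ranks as upper bounds. So $\cS_{j+1}$ is tight, and the bounds
are equalities.

\emph{Step 2.} Put $\cS_{n-2}$ on the $w$-line, with the point whose quadratic
condition involves $x$ at $w=0$ and the other point at $w=1$. (So $g$ is at
$w=e$.) Apply $\MC_{-1/x}$ and twist by $x$ at $1$. The result $\E(x)$ has rank
$n-1$, and $-g_\infty$ is regular unipotent. Moreover
\begin{equation}\label{EQ:401}
\begin{gathered}
\rk(g_0-1)=n-1-m,\qquad \rk(g_0^2-1)\le e,\\
\rk(g_1-x)=m,\qquad \rk\big((g_1-x)(g_1-x^{-1})\big)\le1-e.
\end{gathered}
\end{equation}
By \eqref{EQ:302}, also $\rk(g_1-x^{-1})\le m$.

\emph{Step 3.} Let $\E'(x)$ be the pullback of $\E(x)$ by $w=u^2$. It is
absolutely irreducible by Lemma~\ref{T:302}(a). Let $\cL_x$ have rank one, with
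monodromy $x^{-1}$ at $u=1$ and $x$ at $u=-1$. Then $\E'(x)\otimes\cL_x$ is
tight, since $m+m+e=n$. Put
\[
\V(x,\lambda)=\MC_\lambda(\E'(x)\otimes\cL_x).
\]
It is absolutely irreducible of rank $n$. Its formation commutes with
reduction whenever the conditions on $k,x,\lambda$ hold in the residue field.

Let $\omega$ be a primitive cube root of unity. We use three more coordinates
$z,s,t$, defined by
\[
u=\sqrt{-3}\,z=(s+s^{-1})/2,\qquad t=(-1)^ns^2.
\]

\begin{proposition}\label{T:401}
\textnormal{(a)} Let $x^2\ne1$. The monodromy $G$ of $\V(x,\lambda)$ at $u=1$
has $\rk(G-1)=m$ and is diagonalizable on $\im(G-1)$. Its eigenvalues there are
all $\lambda x^{-2}$, except that for even $n$ one of them is
$\pm\lambda x^{-1}$. At $u=-1$ the same holds with $x^{-1}$ in place of $x$. At
$u=0$ the monodromy is trivial for even $n$, and is a pseudo-reflection of
determinant $\lambda$ for odd $n$.

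\textnormal{(b)} The Zariski closure of the monodromy group of $\V(\omega,-1)$
contains $\SL_n$. Viewed on the $z$-line, its class is fixed by $G_\Q$.

\textnormal{(c)} Over $\C$, the pullbacks to the $s$-line of $\V(1,-1)$ by $u$
and of $\cH(-1)$ by $t$ differ by a Kummer twist of finite order.
\end{proposition}

\begin{proof}
(a) For odd $n$, the operator $g_1$ of \eqref{EQ:401} is diagonalizable, with
eigenvalues $x^{\pm1}$ of multiplicity $m$. So $\det g_0=1$, and $g_0^2$ is a
transvection. For even $n$, $g_0$ is an involution, so $\det g_1=\pm1$. Then
$g_1$ has eigenspaces of dimension $m-1$ for $x^{\pm1}$, and one more
eigenvalue, which is $\pm1$. Now apply Lemma~\ref{T:301}.

(b) The centralizers of $g_0,g_1,g_\infty$ in $\E(\omega)$ have dimensions at
least
\begin{align*}
&m^2+(m-1)^2+1,&&2m^2,&&2m&&(n\text{ odd}),\\
&m^2+(m-1)^2,&&2(m-1)^2+1,&&2m-1&&(n\text{ even}).
\end{align*}
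Each row adds up to $(n-1)^2+2$, so $\E(\omega)$ is rigid \cite[1.1.2]{Ka2}.
Its local conjugacy classes are stable under inversion and under complex
conjugation, so $\E(\omega)\simeq\E(\omega)^\vee\simeq\E(\bar\omega)$.

An element of $G_\Q$ acts on our construction by raising the parameters to a
power and moving the singular points. If it fixes $\omega$, it changes
nothing. Otherwise it replaces $\omega$ by $\bar\omega$ and interchanges the
points $u=\pm1$ of the $z$-line. So it fixes $\cL_\omega$ and $\E'(\omega)$,
and hence $\V=\V(\omega,-1)$.

Suppose that the Zariski closure does not contain $\SL_n$. By
Lemma~\ref{T:302}(b), $\V^\vee\simeq\V\otimes\chi$ with $\chi$ of rank one. At
each finite singular point, (a) shows that the eigenvalue $1$ has larger
multiplicity than any other. So $\chi$ is trivial. Inverting $\MC_{-1}$, we
find $\E'(\omega)\otimes\cL_\omega^{-1}\simeq\E'(\omega)\otimes\cL_\omega$.
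Then $\E'(\omega)$ is reducible on the kernel of $\cL_\omega$, contradicting
Lemma~\ref{T:302}(a).

(c) Since $\cL_1$ is trivial, $\V(1,-1)$ is invariant under $u\mapsto-u$. By
\eqref{EQ:401} and Lemma~\ref{T:301}, its monodromy satisfies
$\rk(G^2-1)\le1-e$ at $u=\pm1$ and $\rk(G-1)=e$ at $u=0$. So its pullback to
the $s$-line is singular only at $0$, $\infty$ and the two points with $t=1$,
where $\rk(G-1)\le 1$. The pullback is irreducible by Lemma~\ref{T:302}(a) and
invariant under $s\mapsto-s$. It therefore descends to the $t$-line. At
$t=0,\infty$ the monodromy of a descent is $\pm\sqrt{-1}$ times a regular
unipotent element. Twist it to be unipotent at $\infty$. The eigenvalue at $0$
is then $\pm1$, and Levelt's theorem identifies the twist with $\cH(-1)$.
\end{proof}

By Lemma~\ref{T:303}(c), the fibre of $\V(\omega,-1)$ at $z\in\Q^\times$ is a
representation $\rho_{z,p}:G_\Q\to\GL_n(\overline\Q_p)$.

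\begin{main}\label{TM:B}
Let $n\ge3$. There are a finite set of primes $\Sigma\supset\{2,3\}$ with
product $D$, a prime $\ell\in\Sigma$, and integers $b,\nu\ge1$ with the
following property. Let $z=y/D^b$, where $y\equiv1\pmod{D^\nu}$ is an integer
outside a set of density zero. Then $\rho_{z,\ell}$ has Zariski dense image in
$\GL_n$, and $\rho_{z,\ell}\simeq r_\iota(\pi_z)$ for a cusp form $\pi_z$ of
type $\Sigma$ on $\GL(n)/\Q$.
\end{main}

Let $\Gamma_1(N)\subset\SL(n,\Z)$ consist of the matrices with last row
$(0,\dots,0,1)$ modulo $N$.

\begin{main}\label{TM:C}
Let $n\ge3$. There is $c>0$ such that, for all large $X$, there are at least
$cX^{1/n}$ pairwise twist inequivalent cusp forms $\pi$ on $\GL(n)/\Q$, of
level $N\le X$, with the following properties.

\textnormal{(a)} $\pi$ contributes to $H^i_{\rm cusp}(\Gamma_1(N),\C)$ whenever
$0\le i-\lfloor n^2/4\rfloor\le\lfloor(n-1)/2\rfloor$.

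\textnormal{(b)} The $\ell$-adic representation $r_\iota(\pi)$ has Zariski
dense image. No nonzero polynomial relation among the coefficients of its
Frobenius polynomials holds on a set of primes of positive upper density.

\textnormal{(c)} $\pi$ is not essentially selfdual, has no nontrivial
self-twist, and is not a functorial product of forms of smaller degree. There
is no field $K$ of degree $d>1$, normal or not, with a cusp form $\eta$ on
$\GL(n/d)/K$ such that $L(s,\pi)=L(s,\eta)$.
\end{main}

\section{Proof of Theorems B, C modulo Theorem A}

\emph{Proof of Theorem~\ref{TM:B}.} Let $U$ be the $z$-line over $\Q$ minus the
points $u=0,\pm1,\infty$, and let $Y$ be its inverse image in the $s$-line. Let
$\ell>n+3$ be a prime, $\zeta$ a primitive $\ell$-th root of unity, and
$F_1=\Q(\omega,\zeta)$. We pull back to $Y$ the five systems
$\W_1,\dots,\W_5$ in the chain
\begin{equation}\label{EQ:501}
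\cH(\zeta)\ \overset{2}{\sim}\ \cH(-\zeta)\ \overset{\ell}{\sim}\
\V(\zeta,-\zeta^2)\ \overset{3}{\sim}\ \V(\omega\zeta,-\zeta^2)\
\overset{\ell}{\sim}\ \V(\omega,-1).
\end{equation}
Modulo the indicated prime, neighbours have the same absolutely irreducible
reduction, up to a Kummer twist. The four reductions are those of
\begin{equation}\label{EQ:502}
\cH(\zeta),\qquad\V(1,-1),\qquad\V(\zeta,-\zeta^2),\qquad\V(\omega,-1).
\end{equation}
The second link uses Proposition~\ref{T:401}(c). By
Proposition~\ref{T:401}(a), the monodromy of $\W_3,\W_4,\W_5$ at $u=0,\pm1$ has
finite order. So does that of $\W_1,\W_2$ at $t=1$, since $\ell\nmid n$.

\medskip
\emph{Step 1: The choice of $\ell$.} Let $\xi$ be an indeterminate. Consider
four collections of local systems on $Y$:
\begin{enumerate}
\item the pullbacks of $\cH(\xi)$ by $t$ and $1/t$, over $\F_2(\xi)$;
\item $\V(1,-1)$, over $\Q$;
\item the pullbacks of $\V(\xi,-\xi^2)$ by $u$ and $-u$, over $\F_3(\xi)$;
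\item $\V(\omega,-1)$, over $\Q(\omega)$.
\end{enumerate}
By Lemma~\ref{T:302}, the connected monodromy group of each system contains
elements with distinct eigenvalues. In (3) the required pseudo-reflection is
the monodromy at $u=0$ for odd $n$, and the square of that at $u=1$ for even
$n$.

For each collection, pass to a subgroup of finite index in $\pi_1(Y(\C))$ with
connected joint Zariski closure. The product of the discriminants is not
identically zero there. So one element $\gamma_i$ has distinct eigenvalues in
all systems of collection $(i)$.

Take $\ell$ so large that the discriminants in (2) and (4) are prime to
$\ell$, and those in (1) and (3) vanish at no primitive $\ell$-th root of
unity. Every $\pi_1(U_\Q)$-conjugate of the $i$-th reduction in \eqref{EQ:502}
is a specialization of a system in collection $(i)$, with $\xi$ sent to such a
root. So every $\pi_1(U_\Q)$-conjugate of $\gamma_i$ has distinct eigenvalues
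in the $i$-th reduction.

\medskip
\emph{Step 2: The choice of $\Sigma$ and $z$.} Let $p$ run over $2,3,\ell$.
Choose $\Sigma$ of odd cardinality, containing $2,3,\ell$ and a prime congruent
to $1$ modulo $\ell$. Take it so large that all the $\rho_{\W_i,p}$ extend over
$\OO_{F_1}[1/D]$. By Abhyankar's lemma they are tame along the boundary.

For $z\in\Q^\times$ put $F=F_1(s)=F_1(\sqrt{-3z^2-1})$. This is an abelian CM
field. Since $s$ is purely imaginary, $t\in F^+$. Let $\rho^i_p$ be the
representation of $G_F$ on the fibre of $\W_i$, at $t$ if $i\le2$ and at $z$ if
$i\ge3$.

Let $z=y/D^{a+\nu!}$ with $y\equiv1\pmod{D^\nu}$. Outside $\Sigma$, $z$ is
integral and $t$ is a unit. So inertia there acts through a local monodromy of
finite order.

At a place above $\Sigma$, as $\nu\to\infty$ we have $z\to\infty$, and
$D^az\to1$ in the profinite completion, uniformly in $y$. One of $t^{\pm1}$
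equals $(-1)^{n+1}12z^2(1+o(1))$ there. The fibres of $\cH(\lambda)$ at $t$ and
at $1/t$ differ by a character of finite order. Indeed, by Levelt's theorem,
inversion changes $\rho_{\cH(\lambda),p}$ by a Kummer sheaf and a constant
character, and inverting twice shows that this character has finite order. We
now apply Lemma~\ref{T:304}, taking first $a$ and then $\nu$ large. All the
$\rho^i_p$ are then special above $\Sigma$, for every $y$. Put $b=a+\nu!$.

Consider the smallest quotient of $\pi_1(U_\Q)$ that determines the cover
$Y_{F_1}$, all the $\rho_{\W_i,p}$ on it, and the three cyclotomic characters.
It is a closed subgroup of a finite product of compact $p$-adic Lie groups. By
Hilbert's irreducibility theorem \cite[\S\S9.7, 10.6]{Se}, $G_\Q$ surjects onto
it at $z$ for all $y$ outside a set of density zero. Fix such a $y$.

Then every $\rho^i_p$ is of type $\Sigma$. At each link of \eqref{EQ:501} the
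two residual representations of $G_F$ are irreducible, and agree up to a
character by Schur's lemma. After a twist of finite order they satisfy
Theorem~\ref{TM:A}(i): take $\sigma$ mapping to $\gamma_i$. Also
$\rho_{z,\ell}$ has Zariski dense image, by Proposition~\ref{T:401}(b) and
because its determinant has infinite order.

\medskip
\emph{Step 3: $\rho^1_\ell$ is $\Sigma$-automorphic.} The two companion
matrices generating $\cH(\zeta)$ are congruent modulo $1-\zeta$. So the
geometric monodromy is residually unipotent. By Lemma~\ref{T:303}(a),
$\bar\rho^1_\ell$ is a sum of powers of $\bar\epsilon$, hence trivial.

Let $c$ be complex conjugation at the tangential base point, and let
$\rho=\rho_{\cH(\zeta),\ell}$. Both $\rho^c$ and $\rho^\vee\epsilon^{1-n}$ are
the normalized extension of $\cH(\zeta^{-1})$. So they are identified by a
pairing, which is symmetric or alternating. Since $cg_\infty c=g_\infty^{-1}$,
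the operator $g_\infty$ is selfadjoint. For an alternating pairing its cyclic
subspaces would be isotropic, which is impossible as $g_\infty$ is regular.
Thus $\rho$ extends to a $\G_n$-valued homomorphism over $F_1^+$ with the
multiplier of section 2. Specializing at $t\in F^+$, we see that $\rho^1_\ell$
is polarized.

The definite quaternion algebra of discriminant $D$ has mass
$\frac1{12}\prod_{r\in\Sigma}(r-1)$, which is divisible by $\ell$. So the
constant function on its class set is congruent modulo $\ell$ to a function
orthogonal to the constants. The Deligne--Serre lemma and the
Jacquet--Langlands correspondence give a newform $f$ of weight $2$ on
$\Gamma_0(D)$ with $\bar\rho_f\simeq1\oplus\bar\epsilon^{-1}$. The restriction
of ${\rm Sym}^{n-1}\rho_f$ to $G_F$ is of type $\Sigma$, polarized and
residually trivial. It is $\Sigma$-automorphic by \cite{NT1} and base change.
Now apply Theorem~\ref{TM:A}(ii).

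\medskip
\emph{Step 4: Conclusion.} By Lemma~\ref{T:303}(b), the $\Sigma$-automorphy of
$\rho^i_p$ does not depend on $p$. Four applications of
Theorem~\ref{TM:A}(i) along \eqref{EQ:501} show that
$\rho_{z,\ell}|_{G_F}$ is $\Sigma$-automorphic. Since $F/\Q$ is abelian, so is
$\rho_{z,\ell}$. \qed

\bigskip
\emph{Proof of Theorem~\ref{TM:C}.} Put $P(y)=y^2+D^{2b}/3$, so that
$u^2-1=-3P(y)/D^{2b}$. This integer is prime to $D$. By the squarefree sieve
for quadratic polynomials, it is squarefree for a positive proportion of the
$y>0$ in Theorem~\ref{TM:B}. We take the corresponding $\pi_z$.

At a prime dividing $P(y)$, the image of inertia is generated by the monodromy
at $u=\pm1$. The conductor exponent is $m$, and the projective image of inertia
has order divisible by $3$. At the other primes outside $\Sigma$, inertia acts
trivially or through a reflection of order two, the latter only if $n$ is odd
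and the prime divides $y$. So the twist class of $\pi_z$ determines $P(y)$, and
hence $y$.

At $r\in\Sigma$, $\pi_z$ is a twist of the Steinberg representation by an
$n$-th root of the local central character. That character has bounded order
by Lemma~\ref{T:303}(a), so the local conductor is bounded. By \eqref{EQ:201}
the level is $O(P(y)^my^e)=O(y^n)$. This gives the count.

Part (a) holds for every cusp form of weight zero and level $N$
\cite[\S3.5]{Cl}. For (b), every nonempty open subset of the image is Zariski
dense. So a proper subvariety meets the image in a closed set of measure zero,
and Chebotarev's theorem applies.

Each possibility excluded in (c) would give a polynomial relation. The
characteristic polynomials of essentially selfdual matrices, and those of
tensor products, lie in subvarieties of dimension less than $n$. A self-twist
forces the trace to vanish on a set of primes of positive density. So does an
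identity $L(s,\pi)=L(s,\eta)$, since a positive density of primes have no
factor of degree one in $K$. \qed

\section{Proof of Theorem A, Part \#1}

In this part we join $\rho_0$ and $\rho_1$ by an approximate family. Write
$\rho_0=r_\iota(\pi_0)$. In case (i) put $L=F$, $\G=\GL_n$ and $r_i=\rho_i$. In
case (ii) put $L=F^+$ and $\G=\G_n$, and let $r_i:G_L\to\G(\overline\Q_p)$
extend $\rho_i$. All homomorphisms to $\G_n$ will have the multiplier of
section 2. For a place of $F^+$ split in $F$ we fix one place above it, and we
identify the two local Galois groups.

Let $E$ be a large $p$-adic field with integers $\OO$, uniformizer $\varpi$ and
residue field $\F$. We assume that it contains all eigenvalues of the
$\rho_i(g)$; these lie in finitely many extensions of a field of definition. We
may also assume that
\[
r_0,r_1:G_L\to\G(\OO)\quad\text{are congruent modulo }\varpi^2 .
\]
After a ramified extension of $E$, a congruence modulo $\varpi$ suffices. This
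is clear in case (i). In case (ii), rescale a basis in which the reduction is
unipotent upper triangular by fractional powers of $p$. We get a lattice on
which $\rho_i$ is residually the identity, and the same is true of its dual
lattice. Choose an orthogonal basis of the first lattice and rescale it to be
orthonormal. The absolute values of the entries of $\rho_i(g)-1$ become the
geometric means of those for the two lattices. In these orthonormal bases,
$r_0$ and $r_1$ have the same reduction.

By a \emph{base change} we mean replacing $F$ by $FK$, with $K/\Q$ a solvable,
totally real Galois extension. We can prescribe finitely many completions of
$K$, and make $K$ linearly disjoint from a given number field
\cite[Lemma 4.1.2]{CHT}. A compact $p$-adic Lie group has open Frattini
subgroup, so we can also make $K$ disjoint from a given $p$-adic Lie extension.
We always choose $K$ so as to preserve hypothesis (i), and to preserve the
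joint image of $\epsilon$ and all representations constructed so far.

After a base change, and in case (i) after adjoining suitably disjoint
imaginary quadratic fields, we may assume the following.
\begin{itemize}
\item Outside $\Sigma$, the $\rho_i$ and $\pi_0$ are unramified. Above
$\Sigma$, the $\rho_i$ are triangular with diagonal $1,\dots,\epsilon^{1-n}$,
and $\pi_0$ is Steinberg.
\item In case (i), $F^+\ne\Q$, and each prime of $\Sigma$ splits in an
imaginary quadratic subfield of $F$.
\item In case (ii), $F/F^+$ is unramified at all finite places and split above
$\Sigma$, and $4$ divides $[F^+:\Q]$.
\end{itemize}

Call $\sigma\in G_{F(\zeta_{p^\infty})}$ \emph{regular} if each of
$\rho_0(\sigma)$, $\rho_1(\sigma)$, and in case (i) also $\bar\rho_0(\sigma)$,
has distinct eigenvalues.

\begin{lemma}\label{T:601}
For each $i$, the $\rho_i(\sigma)$ with $\sigma$ regular span $M_n(E)$. There
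is $\kappa\in G_F$ with $\epsilon(\kappa)\ne1$ such that $\rho_0(\kappa)$ and
$\rho_1(\kappa)$ are scalar.
\end{lemma}

\begin{proof}
Each $\rho_i$ is special at a place not above $p$, so Lemma~\ref{T:302}(b)
applies. Hence the image of any open subgroup of $G_{F(\zeta_{p^\infty})}$ has
Zariski closure containing a principal $\SL_2$. The set of regular elements is
open. It is nonempty by hypothesis in case (i), and by the discriminant
argument of section 5, Step 1, in case (ii). So it contains a coset of an open
subgroup, and Burnside's theorem gives the first claim.

The Lie algebra of the image of $\rho_0\oplus\rho_1\oplus\epsilon$ is
reductive. So $d\epsilon$ is nonzero on its centre, which acts by scalars in
each $\rho_i$.
\end{proof}

Put
\begin{gather*}
A=\OO[[T]],\qquad I=T(T-\varpi)A,\\
A'=\OO[[\varpi T]],\qquad I'=I\cap A'=\varpi^2T(T-\varpi)A'.
\end{gather*}
Evaluation at $T=0,\varpi$ identifies $A'/I'$ with the ring of pairs in $\OO^2$
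that are congruent modulo $\varpi^2$. So $r_0,r_1$ define
$r_{01}:G_L\to\G(A'/I')$.

Consider all lifts to $\GL_n(A')$ of the matrices $r_{01}(\sigma)$ with
$\sigma$ regular. Their $A$-span contains $\varpi^2M_n(I)$, and its image in
$M_n(A/I)$ has finite index by Lemma~\ref{T:601}. So the span contains
$\varpi^{C_0}M_n(A)$ for some $C_0$. Put
\[
C=C_0+{\rm ord}_\varpi(\epsilon(\kappa)-1).
\]
This constant depends only on the image of $(r_{01},\epsilon)$, so \emph{base
change does not affect it}. Let $B$ be the image of $A'$ in
$A/\varpi^{2C+1}I$. The map $B\to A'/I'$ has finite kernel.

\begin{lemma}\label{T:602}
Let $v$ lie above $\Sigma$. On an open subgroup of $G_{F_v}$, $r_{01}$ lifts to
a representation $\rho_v$ over $A'$ that is conjugate over $E[T]$ to an upper
triangular one with diagonal $1,\dots,\epsilon^{1-n}$.
\end{lemma}

\begin{proof}
Write $\rho_i|_{G_{F_v}}=h_i\beta_ih_i^{-1}$ with $\beta_i$ triangular and
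$h_i\in\SL_n(E)$. Using elementary matrices, choose $h\in\SL_n(E[T])$ with
values $h_0,h_1$ at $T=0,\varpi$. We construct a triangular representation
$\beta$ over $E[T]$, of bounded degree in $T$, one superdiagonal at a time.
There is no obstruction for the first. For the $j$-th, with $j\ge2$, there is
none because $H^2(G_{F_v},E(j))=0$. At each stage we add a cocycle linear in
$T$ to match $\beta_0,\beta_1$. On a small open subgroup, $h\beta h^{-1}$ takes
values in $\GL_n(A')$.
\end{proof}

\begin{proposition}\label{T:603}
After a base change, $r_{01}$ has a lift $r:G_L\to\G(B)$ with the following
properties. It is unramified outside $\Sigma$. Above $\Sigma$, each $\rho_v$ is
defined on all of $G_{F_v}$ and lifts $r|_{G_{F_v}}$. The image of
$(r,\epsilon)$ is the full inverse image of that of $(r_{01},\epsilon)$, with
the multiplier kept fixed.
\end{proposition}

\begin{proof}
For the last property we must solve an embedding problem whose kernel is a
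finite $p$-group. By induction we may suppose that the kernel is an irreducible
$\F_p[G_L]$-module $V$. The obstruction in $H^2(G_L,V)$ is trivial at the
infinite places and at almost all finite places. A base change makes it locally
trivial everywhere.

By Poitou--Tate duality, restriction on locally trivial classes in $H^2(V)$ is
dual to corestriction on locally trivial classes in $H^1(V^\vee(1))$. By
Chebotarev's theorem, the latter are inflated from the image of the Galois
group in ${\rm Aut}(V^\vee(1))$. Make a further base change, of degree
divisible by $p$, that preserves this image. Every such class over the new
field is then a restriction, so its corestriction is zero. Thus the obstruction
dies, and we get a lift.

The group $H^1(G_L,V)$ is infinite, as one sees from the Greenberg--Wiles
formula by allowing ramification at many split primes. Only finitely many
classes are inflated from a given compact $p$-adic Lie quotient. If our lift is
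not surjective, we twist it by a class that is not inflated from the old image.
Its image then meets $V$ nontrivially, so contains $V$.

The resulting $r$ is unramified almost everywhere and potentially unramified
outside $\Sigma$. Since $B\to A'/I'$ has finite kernel, $r$ agrees with the
reduction of $\rho_v$ on an open subgroup. A last base change gives the first
two properties.
\end{proof}

\section{Proof of Theorem A, Part \#2}

In this part we make the family exact, and bound a tangent space. The field $F$
is now fixed. Let $S$ consist of the places of $L$ above $\Sigma$, together in
case (i) with those above the primes ramified in $F$. For $v\in S$ not above
$\Sigma$, let $\rho_v$ be any unramified lift of $r|_{G_{F_v}}$ to $A$.

Put $h=C+1$ and $M=M_n(I/\varpi^hI)$, with the adjoint action through $r$.
Since $B$ has finite image in $A/\varpi^h$, this action has finite image. The
Tate dual $M^*=\Hom_{\rm cont}(M,\mu_{p^\infty})$ is an Artinian $A$-module.
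All cocycles $G_{L,S}\to M^*$ factor through one finite quotient of $G_{L,S}$,
and $H^1(G_{L,S},M^*)$ is Artinian. Write $\ad$ for the adjoint representation
of $r_0$ on $M_n(E)$.

\begin{lemma}\label{T:701}
There are regular elements $\sigma_1,\dots,\sigma_q$ such that:

\textnormal{(a)} if $\eta\in H^1(G_{L,S},M^*)$ and $\eta(\sigma_a)$ kills
$I\,r(\sigma_a)$ for every $a$, then $\varpi^C\eta=0$;

\textnormal{(b)} if $\eta\in H^1(G_{L,S},\ad(1))$ and
$\tr(\eta(\sigma_a)\rho_0(\sigma_a))=0$ for every $a$, then $\eta=0$.
\end{lemma}

\begin{proof}
The conditions do not depend on the choice of cocycle, since $\sigma$ fixes
$r(\sigma)$. Both cohomology groups are Artinian, so it suffices to prove the
claims with all regular $\sigma$ in place of the $\sigma_a$.

Let $\tau\in G_F$ lie in the kernel of $(r,\epsilon)$. If $\sigma$ is regular,
so is $\tau\sigma$, and $\eta(\tau\sigma)=\eta(\tau)+\eta(\sigma)$. So in (a),
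$\eta(\tau)$ kills every $I\,r(\sigma)$. By Proposition~\ref{T:603} and the
definition of $C_0$, it kills $\varpi^{C_0}M$. Hence
$\varpi^{C_0}\eta|_{G_F}$ is inflated from the image of $G_F$ under
$(r,\epsilon)$. That image contains a scalar lift of the image of $\kappa$.
This lift is central and acts on $M^*$ by $\epsilon(\kappa)$, so
$\epsilon(\kappa)-1$ kills the cohomology of the image. As $[F:L]$ is prime to
$p$, (a) follows. The proof of (b) is the same, using Lemma~\ref{T:601}.
\end{proof}

For each large $N$ choose a set $Q_N=\{v_{N,1},\dots,v_{N,q}\}$ of places of
$F$ outside $S$, unramified and of degree one over $\Q$, with distinct residue
characteristics. We view them also as places of $L$. We require that
$q_v\equiv1\pmod{p^N}$ for $v\in Q_N$. We also require that Frobenius lifts
$\phi_{N,a}$ tend to $\sigma_a$ in $G_{F,S}$, and are always close enough for
Lemma~\ref{T:701}(a) to hold with $\phi_{N,a}$ in place of $\sigma_a$ and for
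$\bar\rho_0(\phi_{N,a})=\bar\rho_0(\sigma_a)$. Let $\tau_{N,a}$ generate tame
inertia.

\begin{proposition}\label{T:702}
There is a lift $r_N:G_{L,S\cup Q_N}\to\G(A/\varpi^NI)$ of $r_{01}$ with the
following local behaviour. At $v\in S$ it is conjugate to the reduction of
$\rho_v$. At $v_{N,a}$ it is tame, and
$r_N(\tau_{N,a})=1+b_{N,a}\,r_N(\phi_{N,a})$ for some $b_{N,a}\in I$.
\end{proposition}

\begin{proof}
For $j\ge h$, a \emph{solution of order $j$} is a homomorphism to
$\G(A/\varpi^jI)$ that agrees with $r$ modulo $\varpi^hI$ and has this local
behaviour, with conjugating matrices congruent to $1$ modulo $\varpi^hI$. Thus
$r$ is a solution of order $2C+1$.

Take a solution of order $j\le N$. Each local restriction lifts, in the
required form, modulo $\varpi^{j+h}I$. At $S$ we lift the conjugating matrix.
At $v_{N,a}$ we lift the Frobenius matrix $\Phi$ and the scalar
$b\in\varpi^hI$. The tame relation holds because $1+b\Phi$ commutes with $\Phi$
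and $(1+b\Phi)^{p^N}\equiv1\pmod{\varpi^{N+h}I}$.

The ideal $\varpi^jI/\varpi^{j+h}I$ has square zero, and we identify the
matrices over it with $M$. Varying the lifts of $\Phi$ and $b$ changes the
local lift at $v=v_{N,a}$ by an arbitrary element of
\[
L_v=\{\xi\in H^1(G_{F_v},M):\ \xi(\tau_{N,a})\in I\,r(\phi_{N,a})\}.
\]
Let $H^2_c(M)$ be the cohomology of $G_{L,S\cup Q_N}$ with compact support at
$S\cup Q_N$. A continuous set-theoretic global lift, together with the local
lifts, defines a class in it. This class vanishes exactly when there is a
global lift whose restrictions are conjugate under $1+M$ to the local ones. So
the obstruction to extending our solution to order $j+h$ is an element $o$ of
\[
{\rm Ob}={\rm coker}\Big(\bigoplus_{v\in Q_N}L_v\to H^2_c(M)\Big).
\]

Apply Poitou--Tate duality to the finite modules $M/T^iM$ and pass to the
limit. The infinite places play no role, as $L$ is totally imaginary or $p$ is
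odd. The dual of Ob consists of the classes in $H^1(G_{L,S\cup Q_N},M^*)$
orthogonal to every $L_v$. Since $L_v$ contains the unramified classes, these
are unramified at $Q_N$. They satisfy the hypothesis of
Lemma~\ref{T:701}(a). Hence $\varpi^C{\rm Ob}=0$.

Now let $j\ge2C+1$, and reduce our solution to order $j-C\ge h$. Using the same
set-theoretic and local lifts, we see that its obstruction is $\varpi^Co=0$. So
it extends to a solution of order $j-C+h=j+1$. Induction on $j$ finishes the
proof.
\end{proof}

Order the eigenvalues of each $\rho_0(\sigma_a)$. Order those of
$\rho_0(\phi_{N,a})$ so that they have the same reductions and converge to
them. Let $R_N$ be the universal complete local $\OO$-algebra carrying the
following data.
\begin{itemize}
\item A determinant \cite{Ch} of $G_{F,S\cup Q_N}$ lifting that of
$\bar\rho_0$. In case (ii) it is conjugate selfdual up to $\epsilon^{1-n}$.
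\item For each $p$-adic place $v$ of $L$, characters $\chi_{v,i}$ of $G_{F_v}$,
with $\chi_{v,i}\epsilon^{i-1}$ unramified and residually trivial. Every
$g\in G_{F_v}$ has characteristic polynomial $\prod_i(X-\chi_{v,i}(g))$, and
\begin{equation}\label{EQ:701}
\tr\big(g\,(g_1-\chi_{v,1}(g_1))\cdots(g_n-\chi_{v,n}(g_n))\big)=0
\end{equation}
for all $g\in G_F$ and $g_i\in G_{F_v}$.
\item For $v\in Q_N$, characters $t_{v,i}$ of $G_{F_v}$ lifting the residual
ones in the chosen order. Every $g\in G_{F_v}$ has characteristic polynomial
$\prod_i(X-t_{v,i}(g))$.
\end{itemize}
The representation $\rho_0$, with the chosen orderings, defines
$\theta_{0,N}:R_N\to\OO$.

Let $\Delta_N$ be the maximal $p$-quotient of $\prod_{v\in Q_N}(k_v^\times)^n$,
where $k_v$ is the residue field. Let $\Lambda=\OO[[y_1,\dots,y_{nq}]]$ surject
onto $\OO[\Delta_N]$, the $1+y_i$ going to generators. The $t_{v,i}$ make $R_N$
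a $\Lambda$-algebra. The number of generators of $R_N$ is bounded
\cite[Lemma 2.13]{NT2}, so we may write $R_N=P/\fa_N$ for a fixed power series
ring $P$ over $\Lambda$. We let $nq$ of the variables map to the
$t_{v_{N,a},i}(\phi_{N,a})$.

Fix a nonprincipal ultrafilter on the integers $N$. Limits, and the words
``almost all'', refer to it. Put
\[
\fa_\infty=\{\lim f_N:\ f_N\in\fa_N\},\qquad R_\infty=P/\fa_\infty,\qquad
\theta_0=\lim\theta_{0,N}.
\]
For each $j$ we have $R_\infty/\fm^j=R_N/\fm^j$ for almost all $N$. So every
sequence of elements of the $R_N$ has a limit in $R_\infty$. In particular
$R_\infty$ carries a determinant of the ultraproduct $\Gamma$ of the groups
$G_{F,S\cup Q_N}$. The group $G_F$ maps diagonally to $\Gamma$. Put
$\fp_0=\ker\theta_0$.

\begin{proposition}\label{T:703}
There is a homomorphism $\theta_1:R_\infty\to\OO$ whose kernel $\fp_1$ lies on
an irreducible component of ${\rm Spec}\,R_\infty$ through $\fp_0$, with the
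following properties. It kills the $y_i$. It gives the determinant of $\rho_1$
on $G_F$ and the characters $\chi_{v,i}=\epsilon^{1-i}$. For each $a$, it takes
distinct values on the $n$ elements $\lim t_{v_{N,a},i}(\phi_{N,a})$.
\end{proposition}

\begin{proof}
Adjoin to $A/\varpi^NI$ universal ordered roots $\alpha_{a,i}$ of the
characteristic polynomials of the $r_N(\phi_{N,a})$. Take the local factor
given by the residual orderings. Define $t_{v_{N,a},i}$ by
\[
\phi_{N,a}\mapsto\alpha_{a,i},\qquad
\tau_{N,a}\mapsto1+b_{N,a}\alpha_{a,i},
\]
and put $\chi_{v,i}=\epsilon^{1-i}$. By Proposition~\ref{T:702} and
Lemma~\ref{T:602}, this gives a map from $R_N$ to the local factor.

The characteristic polynomials converge in $A[X]$, since $A$ is compact. In the
limit we get a map $R_\infty\to A''$, with $A''$ finite and free over $A$. The
point $\theta_0$ comes from a point of $A''$ above $T=0$. An irreducible
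component of ${\rm Spec}\,A''$ through that point surjects onto
${\rm Spec}\,A$, so it has a point $\theta_1$ above $T=\varpi$. There $I$
vanishes, and the $\alpha_{a,i}$ are the eigenvalues of $\rho_1(\sigma_a)$.
\end{proof}

Put $l_0=n[F^+:\Q]-1$ in case (i), and $l_0=0$ in case (ii).

\begin{proposition}\label{T:704}
The tangent space of $(R_\infty)_{\fp_0}$ has dimension at most $nq-l_0$.
\end{proposition}

\begin{proof}
A tangent vector gives a determinant of $\Gamma$ over the dual numbers
$E[\varepsilon]$. Since $\rho_0$ is absolutely irreducible, it comes from a
representation $\tilde\rho=(1+\varepsilon\xi)\rho_0$, unique up to conjugacy
\cite[Theorem 2.22]{Ch}. The class of $\xi$ determines the tangent vector.
Indeed the characters $\chi_{v,i}$ are distinct at $\theta_0$, as are the
limits of the $t_{v,i}$, so Hensel's lemma recovers their deformations.

The entries of $\tilde\rho(g)$ are fixed linear combinations of finitely many
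traces $\tr\tilde\rho(gg_i)$. So after scaling, $\xi$ is integral, and modulo
each $\varpi^j$ it is the ultraproduct of continuous functions $\xi_N$ on the
$G_{F,S\cup Q_N}$. These are cocycles for almost all $N$. In case (ii) the
class of $\xi$ is $c$-invariant, and we extend it to $L$ by taking half its
corestriction. For $v\in S$ there are finitely many continuous cocycles of
$G_{F_v}$ modulo $\varpi^j$. So $\xi|_{G_{F_v}}$ is continuous, and reduces to
$\xi_N|_{G_{F_v}}$ for almost all $N$.

We claim that $\xi|_{G_{F_v}}\in H^1_f(F_v,\ad)$ for $v\in S$. There is no
nonzero map of Weil--Deligne representations from $\rho_0$ to $\rho_0(1)$ at
$v$. Above $\Sigma$ this holds because $\rho_0$ is special, and elsewhere
because $\pi_{0,v}$ is unramified and generic. So $H^1_f=H^1$ for $v\nmid p$,
and $H^1_f=H^1_g$ for $v\mid p$.

For $v\mid p$, let $V_i$ be the common kernel of the operators
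\[
(\tilde\rho(g_1)-\chi_{v,1}(g_1))\cdots(\tilde\rho(g_i)-\chi_{v,i}(g_i)).
\]
These kernels form a stable filtration, and $G_{F_v}$ acts on $V_i/V_{i-1}$ by
$\chi_{v,i}$. By \eqref{EQ:701} and irreducibility, $V_n$ is the whole space.
So $\tilde\rho|_{G_{F_v}}$ is ordinary, hence semistable \cite{PR}. This proves
the claim.

Let $\xi_a$ be the value of $\xi$ at $(\tau_{N,a})_N$. Since $q_v\to1$, it lies
in the centralizer $Z_a$ of $\rho_0(\sigma_a)$, which has dimension $n$. If all
$\xi_a$ vanish, the $\xi_N$ are unramified at $Q_N$, and $\xi$ comes from
$H^1_f(L,\ad)$.

In general, let $\eta\in H^1_f(L,\ad(1))$ be integral. Apply global reciprocity
to $\xi_N\cup\eta$. The places of $S$ contribute zero, and in the limit we get
\[
\sum_au_a\tr(\xi_a\eta(\sigma_a))=0,
\]
with units $u_a$ depending only on the choice of the $\tau_{N,a}$. By
Lemma~\ref{T:701}(b), this confines $(\xi_a)$ to a subspace of
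$\bigoplus_aZ_a$ of codimension $\dim H^1_f(L,\ad(1))$. So the tangent space
has dimension at most $nq+\dim H^1_f(L,\ad)-\dim H^1_f(L,\ad(1))$. By the
Greenberg--Wiles formula this equals
\[
nq+h^0(L,\ad)+[L:\Q]\frac{n(n-1)}2-\sum_{v\mid\infty}h^0(L_v,\ad).
\]
In case (i), $h^0(L,\ad)=1$ and each $h^0(L_v,\ad)=n^2$. In case (ii) these
numbers are $0$ and $n(n-1)/2$. In both cases the total is $nq-l_0$.
\end{proof}

\begin{corollary}\label{T:705}
Let $H$ be a finitely generated $P$-module supported on
${\rm Spec}\,R_\infty$, with $H_{\fp_0}$ nonzero of dimension at least
$nq-l_0$. Then $\fp_1$ lies in the support of $H$.
\end{corollary}

\begin{proof}
By Proposition~\ref{T:704}, $(R_\infty)_{\fp_0}$ is regular of dimension
$nq-l_0$. So just one component passes through $\fp_0$, and it lies in the
support of $H$. It contains $\fp_1$ by Proposition~\ref{T:703}.
\end{proof}

\section{Proof of Theorem A, Part \#3}

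It remains to produce such a module from automorphic forms.

In case (i), let $X_K$ be the locally symmetric space of $\GL_n/F$ of level
$K$. In case (ii), let $X_K$ be the finite class set of level $K$ of the
definite unitary group for $F/F^+$ that is quasi-split at all finite places.
Then $\pi_0$ descends to this group \cite{La}. We take $K$ hyperspecial outside
$\Sigma$ and Iwahori above $p$. At the other places above $\Sigma$ we take it
inside the Iwahori subgroup, and so small that $K$ is neat.

Consider the Hecke algebra generated by the unramified operators and the
operators $U_{v,i}$ for $v\mid p$. Let $\fm$ be its maximal ideal attached to
$\pi_0$. It is ordinary, because the $U_{v,i}$ act on the Steinberg
representation by roots of unity.

Let $K_0(Q_N)\supset K_1(Q_N)$ be the Iwahori level at $Q_N$ and its subgroup
with quotient $\Delta_N$. At these levels the Hecke algebra also contains the
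commuting torus operators $t_{v,i}$ of \cite[\S2.2]{ACC}. Let $\fn$ be the
maximal ideal attached to $\pi_0$ and our orderings. Then
\[
C_N=R\Gamma(X_{K_1(Q_N)},\OO)_\fn
\]
is a perfect complex of $\OO[\Delta_N]$-modules, and
$C_N\otimes^{\mathbb L}_{\OO[\Delta_N]}\OO=R\Gamma(X_{K_0(Q_N)},\OO)_\fn$. In
case (ii) it is a free module. Let $\TT_N$ be the algebra generated by the
Hecke operators on $C_N$ in the derived category. We use three known facts.

\medskip
(H1) \emph{There are ideals $J_N\subset\TT_N$ with $J_N^\delta=0$, for a
$\delta$ independent of $N$, and $\Lambda$-algebra maps $R_N\to\TT_N/J_N$.
These match Frobenius polynomials with Hecke polynomials, the $t_{v,i}$ with
the operators of that name, and the Frobenius value of
$\chi_{v,i}\epsilon^{i-1}$ with $U_{v,i}/U_{v,i-1}$.}

In case (i) this is \cite[Theorems 3.1.1 and 5.5.1]{ACC}, combined as in
\cite[\S6.6]{ACC}. These two theorems put no restriction on $p$; compare
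\cite{AKT} for $p=2$. Besides our conditions on $F$, $S$ and $Q_N$, they
require $\bar\rho_0$ to be irreducible and decomposed generic. The latter means
that for some prime $l$ split completely in $F$, no two Frobenius eigenvalues
at a place above $l$ have ratio $l$. Any prime with Frobenius close to the
element $\sigma$ of hypothesis (i) will do, since it is $1$ modulo $p$.

In case (ii), let $J_N$ be the nilradical. Its exponent is bounded because the
local spaces of invariants at $p$ and $Q_N$ have dimension at most $n!$. The
identities defining $R_N$ can then be checked on eigenforms. There they follow
from base change \cite{La} and local-global compatibility. At $v\mid p$ the
Frobenius slopes of an ordinary eigenform equal its Hodge--Tate weights, so its
Galois representation is triangular with diagonal $\chi_{v,i}$ (\cite{Ca},
\cite{Ge}).

\medskip
(H2) \emph{In case \textnormal{(i)}, $H^*(X_K,E)_\fm$ is accounted for by cusp
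forms of weight zero, and lies in $l_0+1$ consecutive degrees}
\cite[Theorem 2.4.10]{ACC}. \emph{In case \textnormal{(ii)}, an eigenform on
$X_K$ with irreducible Galois representation has cuspidal base change of weight
zero} \cite{La}.

\medskip
(H3) \emph{Modulo $p^N$, the Iwahori--Hecke algebra at $Q_N$ is the group
algebra of $\Z^{nq}\rtimes W$. Here $W=S_n^q$, and $\Z^{nq}$ is generated by the
Frobenius values of the $t_{v,i}$. The maps between levels $K$ and $K_0(Q_N)$
satisfy}
\[
\res\circ\cores=\sum_{w\in W}w,\qquad
\cores\circ f\circ\res=\sum_{w\in W}w(f)\quad(f\in\OO[\Z^{nq}]),
\]
\emph{where the last sum acts through the Satake isomorphism.} This is the
Bernstein presentation at $q_v=1$.

\medskip
Lift $P\to\TT_N/J_N$ to a $\Lambda$-algebra map $P\to\TT_N$, sending the $nq$
distinguished variables to the corresponding operators. Then $\fa_N^\delta$
maps to zero. The form $\pi_0$ gives an eigenvector at level $K_0(Q_N)$ on
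which $P$ acts by $\theta_{0,N}$.

Each unramified operator at a fixed place, and each $U_{v,i}$, is congruent
modulo $J_N$ to the image of some $f_N\in P$. We call $\theta_1(\lim f_N)$ its
\emph{eigenvalue at $\theta_1$}.

\medskip
{\bf Claim.} \emph{The eigenvalues at $\theta_1$ occur in $H^*(X_K,E)_\fm$.}

\medskip
The Claim implies Theorem~\ref{TM:A}. Indeed (H2) and
Proposition~\ref{T:703} then give a cusp form $\pi_1$ of weight zero,
unramified outside $\Sigma$, with $r_\iota(\pi_1)\simeq\rho_1$. At each place
above $\Sigma$ it has the cuspidal support of the Steinberg representation.
This follows from \eqref{EQ:201} away from $p$, and from the
$U_{v,i}$-eigenvalues above $p$. Being generic, it is Steinberg there. Solvable
descent returns us to the original field.

\medskip
\emph{Proof of the Claim in case \textnormal{(i)}.} The residual Frobenius
eigenvalues at each place of $Q_N$ are distinct. Apply (H3) modulo $\varpi$,
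with $f$ the idempotent of the chosen ordering. Its $W$-conjugates are
orthogonal and add up to $1$. So restriction induces an isomorphism
\[
R\Gamma(X_K,\OO)_\fm\simeq R\Gamma(X_{K_0(Q_N)},\OO)_\fn .
\]
The minimal complexes representing the $C_N$ thus have ranks independent of
$N$. Modulo any open ideal of $\Lambda$ there are finitely many possibilities
for such a complex, its action of $P$ up to homotopy, and this isomorphism.

In the limit we get a bounded complex $C_\infty$ of finite free
$\Lambda$-modules, with $C_\infty/(y)\simeq R\Gamma(X_K,\OO)_\fm$. It has an
action of $P$ up to homotopy, and $\fa_\infty^\delta$ kills $H=H^*(C_\infty)$.
A limit of primitive eigenvectors for the $\theta_{0,N}$ shows that $\theta_0$
occurs in $H^*(X_K,E)_\fm$.

Tensor $C_\infty$ with the completion of $\Lambda[1/p]$ at $(y)$, a regular
local ring of dimension $nq$. Take the direct summand belonging to $\fp_0$. It
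is nonzero, and by (H2) it is represented by a free complex in $l_0+1$
consecutive degrees. The cohomology of such a complex has codimension at most
$l_0$ \cite[Lemma 6.2]{CG}. So $\dim H_{\fp_0}\ge nq-l_0$, and
Corollary~\ref{T:705} gives $H_{\fp_1}\ne0$. Since $(y)\subset\fp_1$,
Nakayama's lemma in the top nonvanishing degree gives
$H^*(C_\infty/(y))_{\fp_1}\ne0$. \qed

\medskip
In case (ii) the ranks of the $C_N$ may be unbounded. The next lemma replaces
finite generation.

\begin{lemma}\label{T:801}
Let $P$ be a power series ring over $\OO$, and let $\fp$ be the kernel of an
$\OO$-algebra map $P\to\OO$. Let $\fa\subset\fp$ be an ideal with
$\dim(P/\fa)_\fp\le d$. Let $V$ be any $P$-module such that:

\textnormal{(a)} $\fm_P$ contains a $V$-regular sequence of length $d+1$;

\textnormal{(b)} for every $j$, the ideal $\fa$ maps into
$\fm_P^j\,{\rm End}_P(V)$;

\textnormal{(c)} $\Hom_P(V,P/\fp)\ne0$.

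Then $V$ has a finitely generated quotient $H$, killed by $\fa$, with $H_\fp$
nonzero of dimension $d$.
\end{lemma}

\begin{proof}
Put $g=\dim P-1-d$ and $\mathcal D=\RHom_P(V,P)$. Since $P$ is complete, local
duality holds for all modules: $H^i(\mathcal D)$ is the Matlis dual of
$H^{\dim P-i}_{\fm_P}(V)$. By (a) it vanishes for $i>g$. Every local cohomology
class is killed by a power of $\fm_P$, so by (b) $\fa$ kills
$H^*(\mathcal D)$.

A finitely generated $P$-module $V'$ is perfect. So
$\mathcal D\otimes^{\mathbb L}V'=\RHom_P(V,V')$, which lies in degrees $\ge0$.
Taking $V'=P/\fp$ and using (c), we see that $\mathcal D_\fp\ne0$. Let $i\le g$
be its lowest nonvanishing degree.

The ideal $\fa P_\fp$ has height at least $g$. Choose $f_1,\dots,f_g\in\fa$
forming a regular sequence in $P_\fp$. The Koszul resolution gives
\[
H^{i-g}\big(\RHom_P(V,P/(f))\big)_\fp=H^i(\mathcal D)_\fp\ne0,
\]
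since the $f_j$ kill $H^i(\mathcal D)$. Hence $i=g$, and there is a map
$V\to P/(f)$ whose image $H$ has $H_\fp\ne0$. As a nonzero submodule of the
Cohen--Macaulay ring $(P/(f))_\fp$, the module $H_\fp$ has dimension $d$.
Finally $\fa H\subset\bigcap_j\fm_P^jH=0$ by (b).
\end{proof}

\emph{Proof of the Claim in case \textnormal{(ii)}.} Let $V$ be the
$\fm_\Lambda$-adic completion of the ultraproduct of the $C_N$. For each $j$,
$C_N/\fm_\Lambda^j$ is free over $\Lambda/\fm_\Lambda^j$ for almost all $N$. So
$V$ is flat over $\Lambda$ \cite[Lemma 4.4.3]{Pan}, and
$\varpi,y_1,\dots,y_{nq}$ is a $V$-regular sequence.

An element of $\fa_\infty^\delta$ is congruent modulo $\fm_P^j$ to an element
of $\fa_N^\delta$ for almost all $N$. This gives (b) of Lemma~\ref{T:801} with
$\fa=\fa_\infty^\delta$. The limit of surjective eigenfunctionals $C_N\to\OO$
for the $\theta_{0,N}$ gives (c) with $\fp=\fp_0$. By the lemma with $d=nq$,
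and Corollary~\ref{T:705}, $V$ has a finitely generated quotient supported at
$\fp_1$. So there is a nonzero functional $\mu:V\to\OO$ on which $P$ acts by
$\theta_1$.

Since $\theta_1(y_i)=0$, $\mu$ factors through the $\varpi$-adically completed
ultraproduct $V_0$ of the $H^0(X_{K_0(Q_N)},\OO)_\fn$. All residual Frobenius
eigenvalues are equal, so these modules are stable under the whole
Iwahori--Hecke algebra. Thus $\Z^{nq}\rtimes W$ acts on $V_0$, and (H3) holds
exactly for the limiting maps between $V_0$ and $H^0(X_K,\OO)_\fm$.

By Proposition~\ref{T:703}, the functionals $\mu\circ w$ transform by distinct
characters of $\Z^{nq}$. Hence
\[
\mu\circ\res\circ\cores=\sum_{w\in W}\mu\circ w\ne0 .
\]
So $\mu\circ\res$ is a nonzero functional on $H^0(X_K,\OO)_\fm$. By (H1) it is
a generalized eigenfunctional with the eigenvalues at $\theta_1$. This proves
the Claim, and with it Theorem~\ref{TM:A}. \qed

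\end{document}
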